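\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\normalfont(\roman*)}}

\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\VC{\mathrm{VC}}
\newcommand{\e}{\varepsilon}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}

\begin{document}

\title[Varieties and subspaces in sets of bounded $\VC_k$-dimension]{Varieties and subspaces in subsets of $\F_p^n$\\ of bounded $\VC_k$-dimension}
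\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $p>k$, a subset of $\F_p^n$ of $\VC_k$-dimension less than $m$ agrees, outside a set of density $\e$, with a union of at most $\exp(r)$ varieties, each cut out by at most $r$ polynomials of degree at most $k$, where $r$ is polynomial in $m$ and $\log(1/\e)$. This is a higher-order form, with quasipolynomial bounds, of a theorem of Alon, Fox and Zhao. For $k=2$, the structure theorem of Terry and Wolf, with the bounds of Sheats and Terry, uses a number of equations that is triply exponential in a power of $1/\e$.

In every characteristic, we show that almost every point lies in an affine subspace of dimension $n^{\Omega(1)}$ which is contained in, or disjoint from, a given set of bounded $\VC_k$-dimension. The same method proves the affine analogue over $\F_2$ of the Erd\H{o}s--Hajnal conjecture, for every forbidden pattern and any number of colours.
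\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Much of structural combinatorics rests on the expectation that an object which omits some small configuration is far from random, and ought therefore to have a short description. In graph theory this expectation takes two familiar forms. The approximate one is that graphs of bounded $\VC$-dimension have very small regularity partitions. The exact one is the conjecture of Erd\H{o}s and Hajnal \cite{EH} that forbidding an induced subgraph forces a clique or an independent set of polynomial size. This paper establishes statements of both kinds for subsets of $\F_p^n$, where $p$ is a fixed prime and $n$ is large.

The configurations in question are those in the following definition, which goes back to Shelah \cite{Shelah} (see also \cite{CPT}). The case $k=1$ is the usual $\VC$-dimension of the family of translates of $A$.

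\begin{definition}[$\VC_k$-dimension]\label{def:vck}
Let $k,m\geq 1$. A subset $A$ of an abelian group $G$ has \emph{$\VC_k$-dimension at least $m$} if there are elements $x_{l,i}\in G$, for $l\in[k]$ and $i\in[m]$, such that for every $T\subseteq[m]^k$ some $z\in G$ satisfies
\[
z+x_{1,i_1}+\dots+x_{k,i_k}\in A\iff (i_1,\dots,i_k)\in T .
\]
We write $\VC_k(A)<m$ when there are no such elements.
\end{definition}

For $k=1$ the structure of these sets was determined by Alon, Fox and Zhao \cite{AFZ}, following work of Terry and Wolf on stable sets \cite{TWstable}. Related results in other groups appear in \cite{Sisask,CoPT}.

\begin{theorem}[Structure theorem for sets of bounded $\VC$-dimension \cite{AFZ}]\label{thm:afz}
Let $A\subseteq\F_p^n$ satisfy $\VC_1(A)<m$, and let $\e\in(0,1/2]$. Then there is a union $Y$ of cosets of a subspace of codimension $O_{p,m}(\log(1/\e))$ such that $|A\Delta Y|\leq\e p^n$.
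\end{theorem}

Terry and Wolf \cite{TW} discovered that raising the arity of the hypothesis raises the degree of the conclusion.

\begin{theorem}[Structure theorem for sets of bounded $\VC_2$-dimension \cite{TW}]\label{thm:tw}
Let $p>2$, let $\e>0$, and let $A\subseteq\F_p^n$ satisfy $\VC_2(A)<m$. Then there are $\ell$ linear forms and $q$ quadratic forms, with $\ell,q=O_{p,m,\e}(1)$, and a union $Y$ of their joint level sets such that $|A\Delta Y|\leq\e p^n$.
\end{theorem}

The quadratic forms can also be taken to have high rank. The proof in \cite{TW} gives bounds of tower type. Terry and Wolf later reduced $q$ to $O_{p,m}(\log(1/\e))$ \cite{TWq}, and Sheats and Terry \cite{ST} reduced $\ell$ to a triple exponential in a power of $1/\e$. For hypergraphs of bounded $\VC_k$-dimension there is a qualitative regularity lemma, due to Chernikov and Towsner \cite{CT}.

The logarithm in Theorem \ref{thm:afz} has a consequence that none of these results share. It allows $\e$ to be exponentially small in $n$, so that $A$ agrees with $Y$ \emph{exactly} on some large subspace. Even a bound polynomial in $1/\e$ on the number of equations would be vacuous in that range. This suggests the following question.

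\begin{question}\label{question}
Can a set of bounded $\VC_k$-dimension be described, to accuracy $\e$, by algebraic sets whose number of defining equations is polynomial in $\log(1/\e)$?
\end{question}

If all the algebraic sets have to come from one list of polynomials, as in Theorem \ref{thm:tw}, then the answer is negative already for $k=2$ (see Proposition \ref{prop:example}). Our first result is that the answer is positive once each of them is allowed its own equations. By a \emph{variety of degree at most $k$ and complexity at most $r$} we mean the set of common zeros in $\F_p^n$ of at most $r$ polynomials of degree at most $k$, not necessarily homogeneous.

\begin{theorem}[Quasipolynomial structure theorem for sets of bounded $\VC_k$-dimension]\label{thm:structure}
For all integers $k\geq1$ and primes $p>k$ there exists $C=C(p,k)$ such that the following holds.

Let $m\geq2$, let $\e\in(0,1/2]$, and put $r=(m\log(1/\e))^C$. Suppose that $A\subseteq\F_p^n$ satisfies $\VC_k(A)<m$. Then there are non-empty varieties $V_1,\dots,V_M$, with $M\leq\exp(r)$, such that
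\begin{enumerate}
\item each $V_i$ has degree at most $k$ and complexity at most $r$;
\item $|A\cap V_i|\geq(1-\e)|V_i|$ for each $i$;
\item $|A\Delta(V_1\cup\dots\cup V_M)|\leq\e p^n$.
\end{enumerate}
\end{theorem}

Applying this to $A$ and to its complement, we cover almost all of $\F_p^n$ by quasipolynomially many varieties on which $A$ has density close to $0$ or $1$. The corresponding exact statement holds in every characteristic. We refer to an affine subspace as a \emph{flat}, and to one of dimension $t$ as a \emph{$t$-flat}.

\begin{theorem}[Homogeneous subspaces for sets of bounded $\VC_k$-dimension]\label{thm:flats}
For all integers $k\geq1$ and all primes $p$ there exists $C=C(p,k)$ such that the following holds.

Let $m\geq 2$ and $t\geq1$ be integers, let $\e\in(0,1/2]$, and let $n\geq(mt\log(1/\e))^C$. Suppose that $A\subseteq\F_p^n$ satisfies $\VC_k(A)<m$. Then all but at most $\e p^n$ points of $\F_p^n$ lie in a $t$-flat that is contained in $A$ or disjoint from $A$.
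\end{theorem}

In particular, for some $c=c(p,k)>0$ and all large $n$, a set of density at least $\exp(-n^c)$ and $\VC_k$-dimension at most $n^c$ contains a flat of dimension at least $n^c$.

Over $\F_2$ a flat is the same thing as a combinatorial cube, and the method applies to every forbidden affine pattern. Say that a colouring $\chi$ of $\F_2^n$ \emph{contains} a colouring $\chi_0$ of $\F_2^k$ if $\chi_0=\chi\circ\iota$ for some injective affine map $\iota:\F_2^k\to\F_2^n$.

\begin{theorem}[Affine Erd\H{o}s--Hajnal theorem over $\F_2$]\label{thm:eh}
For every $k\geq1$ there exists $C=C(k)$ such that the following holds.

Let $\chi_0$ be a colouring of $\F_2^k$, let $t\geq2$, and let $n\geq t^C$. If a colouring $\chi$ of $\F_2^n$ does not contain $\chi_0$, then there is a $t$-flat on which $\chi$ omits one of the colours used by $\chi_0$.
\end{theorem}

Thus, if a class of Boolean functions is closed under composition with injective affine maps and omits even one function, then each of its members on $\F_2^n$ is constant on a flat of dimension $n^{\Omega(1)}$. A random function is constant on no flat of dimension greater than $(1+o(1))\log_2n$. The conclusion was known for functions of bounded $\VC$-dimension, by Theorem \ref{thm:afz}, and for polynomials of bounded degree (see Cohen and Tal \cite{CohenTal}). The latter show that the exponent $C$ must grow with $k$; see Section \ref{subsec:examples}.

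\textbf{Perspectives.} Chun, Douthitt, Ge, Huynh, Kroeker and Nelson \cite{Chun} formulated an Erd\H{o}s--Hajnal conjecture for projective geometries, in which both the pattern and the subspace are linear, and verified it for some patterns of small rank. Theorem \ref{thm:eh} is its affine counterpart over $\F_2$. It does not settle their conjecture, since we cannot ensure that our flats pass through the origin. For odd $p$ we handle patterns on cubes (Proposition \ref{prop:count}), but not arbitrary patterns on flats. The varieties in Theorem \ref{thm:structure} may overlap, and we make no claim about their rank. It would be interesting to know whether they can be made disjoint, and whether complexity $O_{p,k,m}(\log(1/\e))$ is attainable.

\textbf{Overview of the argument.} A missing pattern yields a generalised convolution $D\geq0$ which is concentrated on $A$, and whose mean is polynomial in the error (Lemma \ref{lem:hybrid}). This step is elementary, in the spirit of the embedding arguments in \cite{EH}. The main work is to replace $D$ by a variety or a flat. An inverse theorem alone would only give a tiny correlation. We prove instead a \emph{comparison theorem}, Theorem \ref{thm:comparison}: if $D$ gives one non-negative function noticeably more than $3^k$ times the mass of another, then some variety, and some large flat, gives the first more mass than the second.

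For an ordinary convolution we deduce this from the work of Kelley and Meka \cite{KM}, using a decomposition into spread rectangles modelled on that of Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS}. In general we freeze all but one of the variables defining $D$, which gives a flat of small codimension for many values of the frozen variables. We discard the equations that the two functions cannot detect. The remaining ones depend multiaffinely on the frozen variables, by a recent theorem of Mili\'cevi\'c \cite{Mil}, which is the deepest result that we use. Its quasipolynomial losses affect the number of usable values of the frozen variables, but not the ratio of the two masses. We then pass to a subspace on which the multiaffine maps are constant, much as Gowers \cite{Gowers} passes to subprogressions. This lowers the order of $D$ and needs no symmetry argument, which is why it works in characteristic $2$.

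To obtain varieties we instead lower the degree of a family of varieties indexed by a shift. To the best of our knowledge, the idea of such a positive comparison, with one degree traded for one shift, is due to the work \cite{OAI} on progressions in the integers. We claim no originality for that idea, and we use no result from \cite{OAI}.

\textbf{Outline of the paper.} Section \ref{sec:background} states the results that we quote. In Section \ref{sec:comparison} we define dual functions and prove the comparison theorem, deferring the case of order one to Appendix \ref{app:one}. In Section \ref{sec:main} we deduce Theorems \ref{thm:structure}, \ref{thm:flats} and \ref{thm:eh}, and give two examples.

\textbf{Notational conventions.} Throughout, $G=\F_p^n$ and $A^C=G\setminus A$. We put $e_p(x)=\exp(2\pi ix/p)$. The symbol $\E$ denotes a uniform average, taken over $G$ unless indicated otherwise. The \emph{density} of $X$ on $W$ is $|X\cap W|/|W|$. For $\omega\in\{0,1\}^k$ and $h\in G^k$ we write $\omega\cdot h=\sum_l\omega_lh_l$.

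Implied constants depend only on $p$ and on the order, degree or number of vector variables under discussion. The letter $L$ always denotes a real number with $L\geq2$, so that constant factors may be absorbed into $L^{O(1)}$. We often use without comment that a function bounded above by $1$, with mean at least $\delta>0$, is at least $\delta/2$ on a set of density at least $\delta/2$.

\section{Background on higher-order Fourier analysis}\label{sec:background}

\subsection{Spread sets}

Let $W$ be a flat. A non-empty set $X\subseteq W$ is \emph{$(\lambda,r)$-spread in $W$} if its density on every flat of codimension at most $r$ in $W$ is at most $\lambda$ times its density on $W$. For $X\subseteq G$ we write $\mu_X=(|G|/|X|)1_X$, and we put $u*v(w)=\E_xu(x)v(w-x)$. The next statement is the combination of \cite[Theorems 2.8 and 2.11]{KM}, each applied with parameter $1/8$.

\begin{theorem}[Convolutions of spread sets are nearly uniform \cite{KM}]\label{thm:km}
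For every prime $p$ there exists $C$ such that the following holds. Let $\ell\geq2$ be an even integer, and let $r\geq(L\ell)^C$. If $X,Y\subseteq G$ have density at least $e^{-L}$ and are $(65/64,r)$-spread in $G$, then
\[
\E\,|\mu_X*\mu_Y-1|^\ell\leq4^{-\ell}.
\]
\end{theorem}

\subsection{Freiman multihomomorphisms}

A map $\xi$ \emph{respects} an additive quadruple $a_1+a_2=a_3+a_4$ in its domain if $\xi(a_1)+\xi(a_2)=\xi(a_3)+\xi(a_4)$. The following is a standard consequence of the Balog--Szemer\'edi--Gowers theorem \cite{Gowers} and the work of Sanders \cite{Sanders}. It even holds with polynomial bounds \cite{GGMT}.

\begin{fact}[Approximate homomorphisms]\label{fct:freiman}
Let $B\subseteq G$, and suppose that $\xi:B\to G$ respects at least $e^{-L}|G|^3$ additive quadruples. Then $\xi$ agrees with an affine map at $\exp(-L^{O(1)})|G|$ or more points of $B$.
\end{fact}

A map on a subset of $G^j$ is a \emph{Freiman multihomomorphism} if, whenever all variables but one are fixed, it respects every additive quadruple in the remaining variable. A map on $G^j$ is \emph{multiaffine} if it is affine in each variable. The next theorem holds for every prime $p$.

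\begin{theorem}[Structure of Freiman multihomomorphisms {\cite[Theorem 4]{Mil}}]\label{thm:multi}
Let $H\subseteq G^j$ have density at least $e^{-L}$, and let $\xi:H\to G$ be a Freiman multihomomorphism. Then $\xi$ agrees with a multiaffine map $G^j\to G$ at $\exp(-L^{O(1)})|G|^j$ or more points of $H$.
\end{theorem}

\subsection{The Gowers norms and the rank of a polynomial}

The results of this subsection are needed only for varieties. For $f:G\to\C$, put $\Delta_hf(x)=f(x+h)\overline{f(x)}$ and
\[
\|f\|_{U^s}^{2^s}=\E_{x,h_1,\dots,h_s}\Delta_{h_1}\cdots\Delta_{h_s}f(x).
\]
Recall that $|\E f e_p(R)|\leq\|f\|_{U^s}$ for every polynomial $R$ of degree less than $s$.

\begin{theorem}[Quasipolynomial inverse theorem {\cite[Theorem 2]{Mil}}]\label{thm:inverse}
Let $p\geq s\geq 2$, and let $f:G\to\C$ be $1$-bounded with $\|f\|_{U^s}\geq e^{-L}$. Then $|\E fe_p(Q)|\geq\exp(-L^{O(1)})$ for some polynomial $Q$ of degree at most $s-1$.
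\end{theorem}

For $P:G\to\F_p$ and $d\geq1$, let $\rk_d(P)$ be the least number of polynomials of degree at most $d-1$ whose values determine the value of $P$, or $\infty$ if there is no such collection. Clearly $\rk_d(P+P')\leq\rk_d(P)+\rk_d(P')$. The following theorem was proved independently by Janzer \cite{Janzer} and Mili\'cevi\'c \cite{MilRank}. For $d=1$ it says only that a biased affine function is constant.

\begin{theorem}[Bias implies low rank]\label{thm:rank}
Let $1\leq d<p$, and let $P$ be a polynomial of degree at most $d$ with $|\E e_p(P)|\geq e^{-L}$. Then $\rk_d(P)\leq L^{O(1)}$.
\end{theorem}

\section{Dual functions and the comparison theorem}\label{sec:comparison}

In Section \ref{subsec:dual} we state the comparison theorem and two tools common to both of its parts. The parts are proved in Sections \ref{subsec:flats} and \ref{subsec:varieties}, which are independent of each other.

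\subsection{Dual functions}\label{subsec:dual}

Our generalised convolutions carry an arbitrary weight on the directions of the cube. This freedom is what makes the induction possible.

\begin{definition}[Dual function of order $k$]\label{def:dual}
A \emph{dual function of order $k$} on $G$ is a function of the form
\begin{equation}\label{eq:dual}
D(w)=\E_{h\in G^k}\,c(h)\prod_{\omega\in\{0,1\}^k\setminus\{0\}}f_\omega(w+\omega\cdot h),
\end{equation}
where $c:G^k\to[0,1]$ and $f_\omega:G\to[0,1]$.
\end{definition}

A dual function of order $0$ is a constant in $[0,1]$, and one of order $1$ is a convolution of two $[0,1]$-valued functions.

\begin{theorem}[Comparison theorem]\label{thm:comparison}
For all $k\geq0$ and all primes $p$ there exists $C=C(p,k)$ such that the following holds. Let $D$ be a dual function of order $k$, and let $f,g:G\to[0,1]$ satisfy
\begin{equation}\label{eq:hyp}
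\E\,D\cdot(3^{-k}f-g)\geq e^{-L}.
\end{equation}
\begin{enumerate}
\item If $t\geq1$ is an integer and $n\geq(tL)^C$, then there is a $t$-flat $W$ with $\E_{w\in W}(f-g)(w)>0$.
\item If $p>k$, then there is a variety $V$ of degree at most $k$ and complexity at most $L^C$ with $\E\,1_V\cdot(f-g)\geq\exp(-L^C)$.
\end{enumerate}
\end{theorem}

Each factor of $3$ comes from one application of the next proposition, whose proof is given in Appendix \ref{app:one}.

\begin{proposition}[Comparison in order one]\label{prop:one}
Let $D$ be a dual function of order $1$, and let $f,g:G\to[0,1]$ satisfy $\E\,D\cdot(f/3-g)\geq e^{-L}$. Then there is a flat $W$ of codimension at most $L^{O(1)}$ such that $\E\,1_W\cdot(f-g)\geq\exp(-L^{O(1)})$.
\end{proposition}

The second tool removes from a variety those equations that a given function does not detect.

\begin{lemma}[Pruning]\label{lem:prune}
Let $F:G\to\R$, let $V=\{P_1=\dots=P_r=0\}$, and suppose that $\E F1_V\geq\delta>0$. Then there are linear combinations $R_1,\dots,R_s$ of the $P_i$, with $0\leq s\leq r$, such that $|\E Fe_p(R_i)|\geq\delta/2$ for each $i$, and the variety $V'=\{R_1=\dots=R_s=0\}$ satisfies $\E F1_{V'}\geq\delta/2$.
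\end{lemma}

\begin{proof}
Write $P=(P_1,\dots,P_r)$. Let $\Lambda$ be the span of those $\lambda\in\F_p^r$ for which $|\E Fe_p(\lambda\cdot P)|\geq\delta/2$. Choose a basis $\lambda_1,\dots,\lambda_s$ of $\Lambda$ from among them, and put $R_i=\lambda_i\cdot P$. Since $1_V=p^{-r}\sum_{\lambda\in\F_p^r}e_p(\lambda\cdot P)$ and $1_{V'}=p^{-s}\sum_{\lambda\in\Lambda}e_p(\lambda\cdot P)$, we have
\[
\delta\leq\E F1_V\leq p^{s-r}\,\E F1_{V'}+\delta/2. \qedhere
\]
\end{proof}

\subsection{Comparison with subspaces}\label{subsec:flats}

We shall have to make $L^{O(1)}$ frequencies multiaffine simultaneously. Applying Theorem \ref{thm:multi} to them one after another would be too expensive, so we first cover all large frequencies by a short list of maps.

\begin{lemma}[Large frequencies are multiaffine]\label{lem:linearise}
Let $j\geq0$, let $f_\omega:G\to[-1,1]$ for $\omega\in\{0,1\}^j$, and for $h\in G^j$ put $F_h(w)=\prod_\omega f_\omega(w+\omega\cdot h)$. Call $\xi\in G$ \emph{large at $h$} if $|\E_wF_h(w)e_p(\xi\cdot w)|\geq e^{-L}$.

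There is a family $\calL$ of at most $\exp(L^{O(1)})$ multiaffine maps $G^j\to G$ such that, for all $h$ outside a set of density at most $e^{-L}$, every $\xi$ that is large at $h$ equals $\Phi(h)$ for some $\Phi\in\calL$.
\end{lemma}

\begin{proof}
By Parseval's identity, at most $e^{2L}$ frequencies are large at any given $h$. This deals with $j=0$, so let $j\geq1$. We claim that if $H\subseteq G^j$ has density at least $e^{-L}$, and $\xi(h)$ is large at $h$ for each $h\in H$, then $\xi$ agrees with a multiaffine map at $\exp(-L^{O(1)})|G|^j$ or more points of $H$.

The lemma follows from the claim. Start with $\calL$ empty, and call a pair $(h,\xi)$ covered if $\xi=\Phi(h)$ for some $\Phi\in\calL$. While the conclusion fails, the claim supplies a map covering at least $\exp(-L^{O(1)})|G|^j$ new pairs with $\xi$ large at $h$. There are at most $e^{2L}|G|^j$ such pairs in all, so the process stops after at most $\exp(L^{O(1)})$ steps.

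For the claim we use an argument of Gowers \cite{Gowers}. Fix all coordinates of $h$ but one, which we call $a$. Then $F_h(w)=u(w)v(w+a)$ for some $1$-bounded $u$ and $v$ not depending on $a$. Let $B$ be a set, of density $\beta$, of values of $a$ for which $h\in H$, and write $\xi(a)$ for $\xi(h)$. For a suitable function $b$, unimodular on $B$ and zero elsewhere, the kernel $K(w,x)=b(x-w)e_p(\xi(x-w)\cdot w)$ satisfies $\E_{w,x}u(w)v(x)K(w,x)\geq\beta e^{-L}$. Two applications of the Cauchy--Schwarz inequality give
\[
\beta^4e^{-4L}\leq\E_{w,w',x,x'}K(w,x)K(w',x')\overline{K(w',x)K(w,x')}.
\]
The tuple $(a_1,a_2,a_3,a_4)=(x-w,x'-w',x-w',x'-w)$ is a uniformly distributed additive quadruple. Translating $w,w',x,x'$ by a common element $y$ fixes this tuple, and multiplies the summand by $e_p((\xi(a_1)+\xi(a_2)-\xi(a_3)-\xi(a_4))\cdot y)$. Averaging over $y$, we see that $\xi$ respects at least $\beta^4e^{-4L}|G|^3$ additive quadruples in $B$. By Fact \ref{fct:freiman}, if $\beta\geq\exp(-L^{O(1)})$, then $\xi$ agrees with an affine map on a subset of $B$ of density $\exp(-L^{O(1)})$.

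Now put $H_0=H$. Given $H_{l-1}$, consider the fibres in the $l$th direction on which it has at least half its overall density, and apply the previous paragraph to each. The union $H_l\subseteq H_{l-1}$ of the resulting sets has density at least $\exp(-L^{O(1)})$. After $j$ steps, $\xi$ is a Freiman multihomomorphism on $H_j$, and Theorem \ref{thm:multi} proves the claim.
\end{proof}

By a \emph{box of dimension $N$} in $G^k$ we mean a set $a+U^k$, where $a\in G^k$ and $U\leqslant G$ has dimension $N$. It is important that the same $U$ is used in every coordinate. The next lemma is of a standard kind; compare \cite{CohenTal}.

\begin{lemma}[Partition into boxes]\label{lem:boxes}
For each $k\geq1$ there exists $C$ such that the following holds for all $r,N\geq1$ and $n\geq(2rN)^C$. Given at most $r$ multiaffine functions $G^k\to\F_p$, we can partition $G^k$ into boxes of dimension $N$ on each of which all the functions are constant.
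\end{lemma}

\begin{proof}
We first note that if $n\geq N+kRN^k$, then any $R$ multilinear forms on $G$, each in between $1$ and $k$ variables, vanish identically on a common subspace of dimension $N$. Indeed, suppose they vanish on the span of independent vectors $u_1,\dots,u_i$, where $i<N$, and look for a further vector $u$ in a complement of this span. Each form must vanish on each tuple from $\{u_1,\dots,u_i,u\}$ that involves $u$. These are at most $RN^k$ homogeneous equations in $u$, of degrees between $1$ and $k$. As $n-i>kRN^k$, the Chevalley--Warning theorem provides a non-zero solution.

A multiaffine function on $G^k$ has the form $\sum_{I\subseteq[k]}\beta_I((x_l)_{l\in I})$ with each $\beta_I$ multilinear. Say that it has degree at most $d$ if $\beta_I=0$ whenever $|I|>d$. Suppose that our functions have degree at most $d$, where $d\geq 1$. Choose a subspace $U$ on which all their components with $|I|=d$ vanish; there are at most $2^kr$ such components. For each $a\in G^k$ and each of our functions $P$, the function $x\mapsto P(a+x)$ on $U^k$ is then multiaffine of degree at most $d-1$. Partition $G^k$ into cosets of $U^k$ and repeat inside each coset. After $k$ rounds all the functions are constant. A round that ends in dimension $N'$ can be carried out from dimension $N'+k2^kr(N')^k$, which gives the stated bound.
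\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison} (i)]
We use induction on $k$. If $k=0$, then \eqref{eq:hyp} gives $\E(f-g)>0$, and we average over the cosets of any $t$-dimensional subspace.

Let $k\geq1$, and let $D$ be as in \eqref{eq:dual}. For $h\in G^{k-1}$, with $\omega$ now ranging over $\{0,1\}^{k-1}$, put
\[
\Pi_h(w)=\prod_{\omega\neq0}f_{(\omega,0)}(w+\omega\cdot h),\qquad
D_h(w)=\E_a\,c(h,a)\prod_{\omega}f_{(\omega,1)}(w+a+\omega\cdot h).
\]
Then $D=\E_{h\in G^{k-1}}\Pi_hD_h$, and each $D_h$ is a dual function of order $1$. Let $\phi=3^{-(k-1)}f-g$ and $F_h=\phi\,\Pi_h$.

There is a set $H\subseteq G^{k-1}$ of density at least $e^{-L}/2$ such that $\E\,D_h\Pi_h\cdot(3^{-k}f-g)\geq e^{-L}/2$ for all $h\in H$. For each such $h$, apply Proposition \ref{prop:one} to $D_h$ and the functions $3^{-(k-1)}\Pi_hf$ and $\Pi_hg$. Then apply Lemma \ref{lem:prune} to $F_h$ and the resulting flat. For some $L_1=L^{O(1)}$, which we may take to be at least $L+2$, we obtain a flat
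\[
W_h=\{w:\xi_i(h)\cdot w=b_i(h)\text{ for }1\leq i\leq s(h)\},\qquad s(h)\leq L_1,
\]
such that $\E F_h1_{W_h}\geq e^{-L_1}$ and $|\E_wF_h(w)e_p(\xi_i(h)\cdot w)|\geq e^{-L_1}$ for each $i$.

The functions $F_h$ have the form required by Lemma \ref{lem:linearise}, with $\phi$ at the vertex $0$. Apply that lemma with parameter $L_1$ to obtain a family $\calL$. The exceptional set contains at most half of $H$. For every other $h\in H$, each $\xi_i(h)$ is the value at $h$ of some $\Phi_i\in\calL$. The number of possibilities for the data $(s,\Phi_1,\dots,\Phi_s,b_1,\dots,b_s)$ is at most $\exp(L^{O(1)})$, so one choice serves for all $h$ in a set $H'$ of density at least $\exp(-L^{O(1)})$. Writing $P(w,h)=(\Phi_i(h)\cdot w)_{i\leq s}$ and $b=(b_i)_{i\leq s}$, we conclude that
\begin{equation}\label{eq:twisted}
\E_{(w,h)\in G^k}\,1_{H'}(h)\,1_{P(w,h)=b}\,\Pi_h(w)\phi(w)\geq e^{-L_2}
\end{equation}
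for some $L_2=L^{O(1)}$.

Let $N=\lceil(tL_2)^{C(p,k-1)}\rceil$. The coordinates of $P$ are multiaffine. If $C(p,k)$ is large enough, Lemma \ref{lem:boxes} therefore partitions $G^k$ into boxes of dimension $N$ on which $P$ is constant. On one of these, say $(w_0,h_0)+U^k$, the summand in \eqref{eq:twisted} has average at least $e^{-L_2}$. In particular $P=b$ on this box. Hence $\E_{x\in U}D'(x)\phi(w_0+x)\geq e^{-L_2}$, where
\[
D'(x)=\E_{y\in U^{k-1}}1_{H'}(h_0+y)\prod_{\omega\neq0}f_{(\omega,0)}(w_0+\omega\cdot h_0+x+\omega\cdot y).
\]
This is a dual function of order $k-1$ on $U$. The inductive hypothesis, applied on $U$ to $f(w_0+\cdot)$ and $g(w_0+\cdot)$, gives a $t$-flat in $U$ whose translate by $w_0$ is as required.
\end{proof}

\subsection{Comparison with varieties}\label{subsec:varieties}

The first step is an analogue of Lemma \ref{lem:linearise} for polynomial phases. In its proof we replace a function by the corresponding dual function before applying the inverse theorem, a device that Manners \cite{Manners} calls stashing.

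\begin{lemma}[Correlating polynomials come from a short list]\label{lem:polylist}
Let $d\geq1$ and $p\geq d+2$, and let $\phi,J:G\to[-1,1]$. Call a polynomial $R$ of degree at most $d$ \emph{large at $a\in G$} if $|\E_w\phi(w)J(w+a)e_p(R(w))|\geq e^{-L}$.

There is a family $\calL$ of at most $\exp(L^{O(1)})$ pairs $(Q,Q')$ of polynomials of degree at most $d+1$ such that, for all $a$ outside a set of density at most $e^{-L}$, every $R$ that is large at $a$ satisfies
\begin{equation}\label{eq:explained}
\rk_d\big(R-Q-Q'(\cdot+a)\big)\leq L^{O(1)}
\end{equation}
for some $(Q,Q')\in\calL$.
\end{lemma}

\begin{proof}
We claim that if $H\subseteq G$ has density at least $e^{-L}$, and $R_a$ is large at $a$ for each $a\in H$, then a single pair $(Q,Q')$ satisfies \eqref{eq:explained} with $R=R_a$ for at least $\exp(-L^{O(1)})|G|$ elements $a\in H$.

Choose $b$, unimodular on $H$ and zero elsewhere, so that the bilinear form
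\[
B(u,v)=\E_{a,w}\,b(a)u(w)v(w+a)e_p(R_a(w))
\]
satisfies $B(\phi,J)\geq e^{-2L}$. For any $u,v:G\to\C$, writing $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_{d+1}}$, we have
\[
|B(u,v)|^{2^{d+1}}\leq\E_a\|u\cdot v(\cdot+a)\|_{U^{d+1}}^{2^{d+1}}=\E_{h\in G^{d+1}}(\E\Delta_hu)(\E\Delta_hv).
\]
By the Cauchy--Schwarz inequality, it follows that $|B(u,v)|\leq\|u\|_{U^{d+2}}\|v\|_{U^{d+2}}$.

There is a $1$-bounded function $\psi$ such that $B(u,J)=\E u\psi$ for all $u$. We have $B(\overline\psi,J)=\E|\psi|^2\geq|\E\phi\psi|^2\geq e^{-4L}$, and so $\|\psi\|_{U^{d+2}}\geq e^{-4L}$. Theorem \ref{thm:inverse} gives a polynomial $Q_1$ of degree at most $d+1$ with $|B(e_p(Q_1),J)|\geq\exp(-L^{O(1)})$. The same argument in the second variable gives $Q_2$, also of degree at most $d+1$, with $|B(e_p(Q_1),e_p(Q_2))|\geq\exp(-L^{O(1)})$.

Put $T_a=R_a+Q_2(\cdot+a)-Q_2$, which has degree at most $d$. There is then a set $H_1\subseteq H$ of density at least $\exp(-L^{O(1)})$ such that
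\begin{equation}\label{eq:biased}
|\E e_p(Q_1+Q_2+T_a)|\geq\exp(-L^{O(1)})\qquad(a\in H_1).
\end{equation}
Applying Theorem \ref{thm:rank} in degree $d+1$ for one such $a$, we find that $Q_1+Q_2$ is a function of a tuple $P$ of $r\leq L^{O(1)}$ polynomials of degree at most $d$. Fourier expansion on $\F_p^r$ gives $e_p(Q_1+Q_2)=\sum_{\lambda}c_\lambda e_p(\lambda\cdot P)$ with $|c_\lambda|\leq1$. By \eqref{eq:biased} and the pigeonhole principle, there is one $\lambda$ such that $|\E e_p(\lambda\cdot P+T_a)|\geq\exp(-L^{O(1)})$ for at least $p^{-r}|H_1|$ elements $a\in H_1$. For these, Theorem \ref{thm:rank} in degree $d$ gives $\rk_d(\lambda\cdot P+T_a)\leq L^{O(1)}$. This is the claim, with $Q=Q_2-\lambda\cdot P$ and $Q'=-Q_2$.

Now let $\delta=e^{-L}$. For each $a$, let $\calN_a$ be a maximal set of polynomials that are large at $a$ and satisfy $|\E e_p(R-R')|<\delta^2/2$ for distinct $R,R'\in\calN_a$. For suitable unimodular coefficients $z_R$ we have
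\[
\delta^2|\calN_a|^2\leq\E\Big|\sum_{R\in\calN_a}z_Re_p(R)\Big|^2\leq|\calN_a|+\delta^2|\calN_a|^2/2,
\]
so $|\calN_a|\leq2\delta^{-2}$. Apply the claim greedily to the pairs $(a,R)$ with $R\in\calN_a$, exactly as in Lemma \ref{lem:linearise}. This gives the conclusion for all members of $\calN_a$. If $R$ is any polynomial that is large at $a$, then maximality and Theorem \ref{thm:rank} give $R'\in\calN_a$ with $\rk_d(R-R')\leq L^{O(1)}$. The conclusion for $R$ follows by subadditivity of the rank.
\end{proof}

\begin{proposition}[Lowering the degree]\label{prop:lower}
Let $d\geq1$ and $p\geq d+2$. Let $\phi:G\to[-1,1]$ and $J:G\to[0,1]$, and for each $a\in G$ let $V_a$ be a variety of degree at most $d$ and complexity at most $L$. Suppose that
\[
\E_{a,w}\,\phi(w)J(w+a)1_{V_a}(w)\geq e^{-L}.
\]
Then there are varieties $V,V'$ of degree at most $d+1$, and varieties $Z_a$ of degree at most $d-1$, all of complexity at most $L^{O(1)}$, such that
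\[
\E_{a,w}\,(\phi1_V)(w)\,(J1_{V'})(w+a)\,1_{Z_a}(w)\geq\exp(-L^{O(1)}).
\]
\end{proposition}

\begin{proof}
Put $F_a(w)=\phi(w)J(w+a)$. For all $a$ in a set $H$ of density at least $e^{-L}/2$ we have $\E F_a1_{V_a}\geq e^{-L}/2$. For these $a$, Lemma \ref{lem:prune} gives a variety $\widetilde V_a=\{R_{a,1}=\dots=R_{a,s(a)}=0\}$ of degree at most $d$, with $s(a)\leq L$, such that $\E F_a1_{\widetilde V_a}$ and all the $|\E F_ae_p(R_{a,i})|$ are at least $e^{-L}/4$.

Apply Lemma \ref{lem:polylist} with parameter $L+2$, discard the exceptional set, and use the pigeonhole principle. We obtain an integer $s$, pairs $(Q_i,Q_i')$ for $i\leq s$, and a set $H'\subseteq H$ of density at least $\exp(-L^{O(1)})$ such that, for $a\in H'$, we have $s(a)=s$ and
\[
\rk_d\big(R_{a,i}-Q_i-Q_i'(\cdot+a)\big)\leq L^{O(1)}\qquad(i\leq s).
\]
Thus $\widetilde V_a$ is a union of joint level sets of the $Q_i$, the $Q_i'(\cdot+a)$, and at most $L^{O(1)}$ polynomials of degree at most $d-1$, which may depend on $a$. There are at most $\exp(L^{O(1)})$ such level sets, so one of them, say $E_a$, satisfies $\E F_a1_{E_a}\geq\exp(-L^{O(1)})$.

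Shrinking $H'$ by a factor of at most $p^{2s}$, we may assume that the values $b_i$ of $Q_i$ and $b_i'$ of $Q_i'(\cdot+a)$ on $E_a$ do not depend on $a$. Let $V=\{Q_i=b_i\text{ for all }i\}$ and $V'=\{Q_i'=b_i'\text{ for all }i\}$. For $a\in H'$ let $Z_a$ be defined by the remaining equations of $E_a$, and for $a\notin H'$ let $Z_a$ be the empty variety $\{1=0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comparison} (ii)]
We again use induction on $k$. For $k=0$ take $V=G$. For $k\geq1$, put $J=f_{(0,\dots,0,1)}$ and write $D(w)=\E_aJ(w+a)D^a(w)$, where
\[
D^a(w)=\E_{h\in G^{k-1}}\,c(h,a)\prod_{\omega\in\{0,1\}^{k-1}\setminus\{0\}}f_{(\omega,0)}(w+\omega\cdot h)f_{(\omega,1)}(w+a+\omega\cdot h)
\]
is a dual function of order $k-1$. For a set of $a$ of density at least $e^{-L}/2$, we have $\E\,D^aJ(\cdot+a)\cdot(3^{-k}f-g)\geq e^{-L}/2$. For each such $a$, apply the inductive hypothesis to $D^a$ and the functions $J(\cdot+a)f/3$ and $J(\cdot+a)g$, and call the resulting variety $V_a$. For other $a$ let $V_a$ be empty. These varieties have degree at most $k-1$ and complexity at most $L^{O(1)}$, and with $\phi=f/3-g$ we have
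\[
\E_{a,w}\,\phi(w)J(w+a)1_{V_a}(w)\geq\exp(-L^{O(1)}).
\]

Apply Proposition \ref{prop:lower} with $d=k-1,k-2,\dots,1$ in turn, as we may since $p\geq k+1$. A variety of degree $0$ is either empty or all of $G$. We therefore end with a variety $V_0$ of degree at most $k$ and complexity at most $L^{O(1)}$, a function $J_0:G\to[0,1]$ and a set $H_0\subseteq G$ such that
\[
\E_w\,(\phi1_{V_0})(w)\;\E_a1_{H_0}(a)J_0(w+a)\geq\exp(-L^{O(1)}).
\]
The inner average is a dual function of order $1$. Proposition \ref{prop:one}, applied to $f1_{V_0}$ and $g1_{V_0}$, gives a flat $W$ for which $V=V_0\cap W$ has the required properties.
\end{proof}

One immediate consequence is an approximate Bogolyubov lemma of every order. For $k=2$ it may be compared with the quadratic Bogolyubov theorems of Castro-Silva, Golovnev, Gur and Wolf \cite{CGGW} and of Peluse \cite{Peluse}. The former works over $\F_2$ and has no exceptional points, but its complexity is polynomial in $1/\alpha$.

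\begin{corollary}[Higher-order Bogolyubov lemma]\label{cor:bog}
Let $p>k\geq1$, let $\e\in(0,1/2]$, and let $A\subseteq G$ have density $\alpha>0$. There is a non-empty variety $V$ of degree at most $k$ and complexity at most $\log^{O(1)}(2/(\alpha\e))$ such that all but at most $\e|V|$ points $w\in V$ satisfy
\[
\E_{h\in G^{k+1}}\prod_{\omega\in\{0,1\}^{k+1}\setminus\{0\}}1_A(w+\omega\cdot h)\geq\tfrac12\,3^{-k}\e\,\alpha^{2^{k+1}}.
\]
\end{corollary}

\begin{proof}
Denote the left-hand side by $D(w)$. Averaging over $h_{k+1}$ first shows that $D$ is a dual function of order $k$. Also $\E D\geq\E D1_A=\|1_A\|_{U^{k+1}}^{2^{k+1}}\geq\alpha^{2^{k+1}}$. Let $g$ be the indicator function of the set where the inequality fails, and let $f=\e$. Then $\E D\cdot(3^{-k}f-g)\geq\frac123^{-k}\e\alpha^{2^{k+1}}$, and Theorem \ref{thm:comparison} (ii) applies.
\end{proof}

\section{Proving the structure theorems for sets of bounded $\VC_k$-dimension}\label{sec:main}

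\subsection{From a missing pattern to a dual function}

The following lemma is the only place where the hypothesis on the $\VC_k$-dimension is used. The set $S$ in it is an arbitrary subset of $A$, which will allow us to iterate.

\begin{lemma}[Dual functions concentrated on $A$]\label{lem:hybrid}
Let $k\geq1$ and $m\geq2$, and let $A\subseteq G$ satisfy $\VC_k(A)<m$. Let $S\subseteq A$ have density $\sigma>0$ in $G$, and let $\kappa\in(0,1]$. Then there is a dual function $D$ of order $k$ such that
\[
\E\,D\cdot(3^{-k}\kappa1_S-1_{A^C})\geq\Big(\frac{\sigma\kappa}{4\cdot3^k}\Big)^{m^k}.
\]
\end{lemma}

\begin{proof}
Put $N=m^k$ and $\delta=\kappa/(2\cdot3^k)$. For $x=(x_{l,i})\in G^{km}$ and $\mathbf i\in[m]^k$, write $x_{\mathbf i}=x_{1,i_1}+\dots+x_{k,i_k}$. By $k$ applications of Jensen's inequality, one for each value of $l$,
\[
\E_{z,x}\prod_{\mathbf i\in[m]^k}1_S(z+x_{\mathbf i})\geq\sigma^N.
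\]
For each $x$, some $T\subseteq[m]^k$ is not of the form $\{\mathbf i:z+x_{\mathbf i}\in A\}$ for any $z$. Let $T(x)$ be the first such set in a fixed ordering. Translating all of $x_{l,1},\dots,x_{l,m}$ by the same element does not change $T(x)$. Choose $T$ so that $\Omega=\{x:T(x)=T\}$ satisfies
\[
\tau_0:=\E_{z,x}1_\Omega(x)\prod_{\mathbf i}1_S(z+x_{\mathbf i})\geq(\sigma/2)^N.
\]

Replace the factors $1_S(z+x_{\mathbf i})$ with $\mathbf i\notin T$ by $1_{A^C}(z+x_{\mathbf i})$, one at a time, and let $\tau_j$ be the value of the average after $j$ replacements. Since $S\subseteq A$, the last value is $0$. Hence there is a least $j$ with $\tau_{j+1}<\delta\tau_j$. We have $j<N$ and $\tau_j\geq\delta^j\tau_0$, so
\begin{equation}\label{eq:drop}
2\delta\tau_j-\tau_{j+1}\geq\delta\tau_j\geq(\sigma\delta/2)^N.
\end{equation}
After relabelling, the factor replaced at this step has index $\mathbf 1=(1,\dots,1)$. For $\mathbf i\neq\mathbf 1$, let $g_{\mathbf i}\in\{1_S,1_{A^C}\}$ be the function occupying position $\mathbf i$ at this step.

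Substitute $w=z+x_{\mathbf 1}$, and $x_{l,i}=x_{l,1}+h_l+y_{l,i}$ for $i\geq2$. If $w$ and all the $x_{l,1}$, $h_l$ and $y_{l,i}$ are independent and uniform, then $(z,x)$ is uniform. Moreover, $1_\Omega(x)$ is a function $c_y(h)$ of $y$ and $h$ alone, and
\[
z+x_{\mathbf i}=w+\omega(\mathbf i)\cdot h+y_{\mathbf i},
\]
where $\omega(\mathbf i)_l=1$ exactly when $i_l\neq1$, and $y_{\mathbf i}=\sum_{l:\,i_l\neq1}y_{l,i_l}$. For each $y$, the function
\[
D_y(w)=\E_{h\in G^k}\,c_y(h)\prod_{\omega\neq0}\ \prod_{\mathbf i:\,\omega(\mathbf i)=\omega}g_{\mathbf i}(w+\omega\cdot h+y_{\mathbf i})
\]
is a dual function of order $k$. The left-hand side of \eqref{eq:drop} is the average over $y$ of $\E\,D_y\cdot(2\delta1_S-1_{A^C})$, so some $D_y$ is as required.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Suppose that $V_1,\dots,V_{i-1}$ have been chosen, and let $S_i=A\setminus(V_1\cup\dots\cup V_{i-1})$. If $|S_i|<\e|G|/2$, stop. Otherwise, apply Lemma \ref{lem:hybrid} with $S=S_i$ and $\kappa=\e/2$. This verifies \eqref{eq:hyp} for $f=(\e/2)1_{S_i}$ and $g=1_{A^C}$, with $L=m^k\log(16\cdot3^k/\e^2)$. If $C$ is large enough, Theorem \ref{thm:comparison} (ii) gives a variety $V_i$ of degree at most $k$ and complexity at most $r$ such that
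\[
(\e/2)|V_i\cap S_i|-|V_i\setminus A|\geq e^{-r}|G|.
\]
In particular $|V_i\setminus A|\leq(\e/2)|V_i\cap S_i|$, which gives (ii). The sets $V_i\cap S_i$ are disjoint and have size at least $e^{-r}|G|$, so the process stops after $M\leq e^r$ steps. The union $Y$ of the $V_i$ then satisfies $|A\setminus Y|<\e|G|/2$ and
\[
|Y\setminus A|\leq(\e/2)\sum_i|V_i\cap S_i|\leq\e|G|/2,
\]
which gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flats}]
Let $S$ be the set of points of $A$ that lie in no $t$-flat contained in $A$, and suppose that $|S|\geq\e|G|/2$. Lemma \ref{lem:hybrid} with $\kappa=p^{-t}$ verifies \eqref{eq:hyp} for $f=p^{-t}1_S$ and $g=1_{A^C}$, with $L=m^k\log(8\cdot3^kp^t/\e)$. If $C$ is large enough, Theorem \ref{thm:comparison} (i) gives a $t$-flat $W$ with
\[
|W\setminus A|<p^{-t}|W\cap S|\leq1.
\]
Thus $W$ is contained in $A$ and meets $S$, a contradiction. Hence $|S|<\e|G|/2$. Since $\VC_k(A^C)<m$, the same argument applies to $A^C$.
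\end{proof}

Theorem \ref{thm:eh} will follow from a counting statement that holds for every prime.

\begin{proposition}[Cubes across sets that meet every flat]\label{prop:count}
For all $k\geq1$ and all primes $p$ there exists $C$ such that the following holds for $t\geq2$ and $n\geq t^C$. If each of the sets $A_\omega\subseteq G$, for $\omega\in\{0,1\}^k$, meets every $t$-flat, then
\[
\E_{w\in G,\,h\in G^k}\prod_{\omega\in\{0,1\}^k}1_{A_\omega}(w+\omega\cdot h)\geq\gamma^{2^k},\qquad\text{where }\gamma=\frac{p^{-t}}{2\cdot3^k}.
\]
\end{proposition}

\begin{proof}
Order the vertices of $\{0,1\}^k$, and let $\tau_j$ be the average obtained by keeping only the first $j$ factors. We show that $\tau_j\geq\gamma^j$, starting from $\tau_0=1$. Suppose this holds for some $j<2^k$, and let $\omega^*$ be the next vertex. Take $w+\omega^*\cdot h$ as the new base point, and change the sign of $h_l$ whenever $\omega^*_l=1$. This permutes the vertices and moves $\omega^*$ to $0$. It shows that $\tau_j=\E D$ and $\tau_{j+1}=\E D1_{A_{\omega^*}}$ for a dual function $D$ of order $k$. If $\tau_{j+1}<\gamma\tau_j$, then
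\[
\E\,D\cdot(3^{-k}p^{-t}-1_{A_{\omega^*}})=2\gamma\tau_j-\tau_{j+1}\geq\gamma^{2^k}=e^{-O(t)}.
\]
Theorem \ref{thm:comparison} (i) then gives a $t$-flat on which $A_{\omega^*}$ has density less than $p^{-t}$. Such a flat is disjoint from $A_{\omega^*}$, contrary to hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eh}]
Suppose that every colour used by $\chi_0$ appears on every $t$-flat. Apply Proposition \ref{prop:count} with $p=2$ and $A_\omega=\{x:\chi(x)=\chi_0(\omega)\}$. We find that a proportion at least $2^{-O(t)}$ of the affine maps $\iota(\omega)=w+\omega\cdot h$ satisfy $\chi\circ\iota=\chi_0$. The proportion that are not injective is at most $2^{k-n}$, which is smaller if $C$ is large enough. Hence $\chi$ contains $\chi_0$.
\end{proof}

\subsection{Two examples}\label{subsec:examples}

The first example is well known (see \cite{CohenTal}). Let $k\geq2$, and let $P$ be a uniformly random polynomial of degree at most $k$ on $\F_2^n$. The sum of $P$ over any $(k+1)$-dimensional cube is zero. Hence its zero set has $\VC_k$-dimension less than $2$, and $P$ does not contain the indicator function of a point of $\F_2^{k+1}$. The probability that $P$ is constant on a given $t$-flat is at most $2^{-\binom tk}$, and there are at most $2^{n(t+1)}$ such flats. So some $P$ is constant on no flat of dimension greater than $O(n^{1/(k-1)})$. The bounds in Theorems \ref{thm:flats} and \ref{thm:eh} therefore have the correct shape in $t$.

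The second example shows that the varieties in Theorem \ref{thm:structure} cannot be replaced by the atoms of a single quadratic factor of comparable complexity.

\begin{proposition}[A single factor does not suffice]\label{prop:example}
Let $p>2$. For arbitrarily small $\e>0$ and all sufficiently large $n$, there is $A\subseteq\F_p^n$ with $\VC_2(A)<2$ and the following property. If $Y$ is a union of joint level sets of $q$ polynomials of degree at most $2$, and $|A\Delta Y|\leq\e p^n$, then $q=\Omega(\e^{-1/2})$.
\end{proposition}

\begin{proof}
Let $s$ be large, and put $\e=p^{-s-1}/4$. Regard the parabola $S=\{(a,a^2):a\in\F_{p^s}\}$ as a subset of $\F_p^{2s}$. Every non-zero element has at most one representation as a difference of two elements of $S$. Write points of $G$ as $(u,v)\in\F_p^{2s}\times\F_p^{n-2s}$, assign distinct coordinates $v_u$ of $v$ to the elements $u\in S$, and let
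\[
A=\{(u,v):u\in S,\ v_u=0\}.
\]
If the four vertices of a parallelogram have the same first component and three of them lie in $A$, then so does the fourth.

Suppose that all four points $x_i+y_j+z$, with $i,j\in[2]$, lie in $A$, and that exactly three of the points $x_i+y_j+z'$ do. By uniqueness of differences in $S$, either $x_1,x_2$ or $y_1,y_2$ have equal first components; say $x_1,x_2$ do. If $y_1,y_2$ do too, then the points $x_i+y_j+z'$ contradict the observation about parallelograms. Otherwise, uniqueness of differences shows that $z$ and $z'$ have equal first components. Then the points $x_i+y_j+z$ and $x_i+y_j+z'$, for $i\in[2]$ and the appropriate $j$, give the same contradiction. Hence $\VC_2(A)<2$.

Now let $Y$ be as in the statement, defined by $Q=(Q_1,\dots,Q_q)$. Write
\[
Q_i(u,v)=v^TM_iv+(B_iu+b_i)\cdot v+Q_i(u,0)
\]
with $M_i$ symmetric, and put $M_\lambda=\sum_i\lambda_iM_i$. For at least half of the $u\in S$, the fibres of $A$ and $Y$ over $u$ differ on a set of density at most $1/(2p)$. For these $u$ we have $|\E_v1_Y(u,v)e_p(-v_u)|\geq1/(2p)$. Expanding $1_Y$ in the functions $e_p(\lambda\cdot Q)$, we find $\lambda\in\F_p^q$, depending on $u$, such that
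\[
|\E_ve_p(\lambda\cdot Q(u,v)-v_u)|\geq p^{-q-2}.
\]
By the evaluation of Gauss sums, $M_\lambda$ has rank at most $2q+4$, and its image contains $\sum_i\lambda_i(B_iu+b_i)-\mathbf e_u$, where $\mathbf e_u$ is the basis vector corresponding to $v_u$.

The span of all $\lambda$ for which $M_\lambda$ has rank at most $2q+4$ has a basis consisting of such $\lambda$. The images of these $M_\lambda$ therefore lie in a common space of dimension at most $q(2q+4)$. Adding the images of the $B_i$ and the vectors $b_i$, we obtain a space of dimension at most $q(2q+2s+5)$ containing at least $p^s/2$ of the vectors $\mathbf e_u$. It follows that $q=\Omega(p^{s/2})$.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:one}}\label{app:one}

We need the usual decomposition of a set into spread pieces.

\begin{lemma}[Spread decomposition]\label{lem:spread}
Let $Z$ be a subset of a flat $W$, and let $\tau\in(0,1)$, $\lambda>1$ and $r\geq1$. Then $Z$ can be partitioned into a remainder of density less than $\tau$ on $W$, and pieces $Z_i$ with the following property. Each $Z_i$ lies in a flat $W_i$ of codimension at most $r\log(1/\tau)/\log\lambda$ in $W$, has density at least $\tau$ on $W_i$, and is $(\lambda,r)$-spread in $W_i$.
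\end{lemma}

\begin{proof}
Suppose that what is left of $Z$ has density at least $\tau$ on $W$. For as long as possible, pass to a flat of relative codimension at most $r$ on which its density increases by a factor of more than $\lambda$. This stops after at most $\log(1/\tau)/\log\lambda$ steps. Remove the part of the set lying in the final flat, and repeat.
\end{proof}

The three-stage partition below follows \cite{JLLOS}. We apply it just once, to a rectangle chosen extremally with respect to $f$ and $g$.

\begin{proof}[Proof of Proposition \ref{prop:one}]
Put $\phi=f/3-g$, so that $|\phi|\leq1$. The hypothesis says that $\E_{x,y}u(x)v(y)\phi(x+y)\geq e^{-L}$ for some $u,v:G\to[0,1]$. The left-hand side is affine in each value of $u$ and $v$, so we may assume that both are indicator functions.

Let $\eta=1/200$, and let $\ell$ be the least even integer with $\ell\geq3L$. Let $r_0=L^{O(1)}$ be an integer large enough for Theorem \ref{thm:km} to apply with this $\ell$ to sets of density at least $e^{-7L}$. Put
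\[
s=\Big\lceil\frac{7Lr_0}{\log(65/64)}\Big\rceil,\qquad r_1=r_0+s,\qquad\rho=s+\frac{7Lr_1}{\log(1+\eta^2)}.
\]
All of these are at most $L^{O(1)}$. Note that $(1-\eta)\eta e^{-4L}\geq e^{-7L}$.

\smallskip
\emph{Choosing a rectangle.} By a \emph{rectangle} we mean a triple $R=(X,Y,V)$, where $V\leqslant G$, and each of $X$ and $Y$ is a non-empty subset of a coset of $V$. Define
\[
a(R)=\E_{x\in X,\,y\in Y}\phi(x+y),\qquad\sigma(R)=\frac{|X||Y|}{|V|^2},\qquad\Psi(R)=a(R)\,\sigma(R)^{1/4}\,2^{-\codim(V)/\rho}.
\]
The supports of $u$ and $v$, with $V=G$, form a rectangle with $\Psi\geq e^{-L}$. Let $R=(X,Y,V)$ maximise $\Psi$, and write $a=a(R)$. Let $\alpha$ and $\beta$ be the densities of $X$ and $Y$ on their cosets of $V$. Since each factor in $\Psi$ is at most $1$, we have
\[
a\geq e^{-L},\qquad\alpha,\beta\geq\alpha\beta\geq e^{-4L},\qquad\codim V\leq2L\rho.
\]
By maximality, every rectangle $R'=(X',Y',V')$ in which $V'$ has codimension at most $\rho$ in $V$ satisfies
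\begin{equation}\label{eq:maximal}
\sum_{x\in X',\,y\in Y'}\phi(x+y)=a(R')\sigma(R')|V'|^2\leq2a\,(\alpha\beta)^{1/4}\,\sigma(R')^{3/4}\,|V'|^2.
\end{equation}
We now partition $X\times Y$ in three stages. At each stage we discard some parts, and use \eqref{eq:maximal} to bound their contribution to the sum of $\phi(x+y)$ over $X\times Y$, which is $a|X||Y|$. Empty parts are ignored.

\smallskip
\emph{First stage.} Apply Lemma \ref{lem:spread} to $X$ in its coset of $V$, with parameters $\tau=\eta\alpha$, $\lambda=1+\eta^2$ and $r=r_1$. We obtain a remainder $X_0$ and pieces $X_i$. Each piece is $(1+\eta^2,r_1)$-spread in a coset of some $V_i\leqslant V$, on which it has density $\alpha_i\geq\eta\alpha$, and $V_i$ has codimension at most $\rho-s$ in $V$. Discard $X_0\times Y$. By \eqref{eq:maximal} with $V'=V$, its contribution is at most $2\eta^{3/4}a|X||Y|$.

\smallskip
\emph{Second stage.} Fix a piece $X_i$. The coset of $V$ containing $Y$ splits into $|V|/|V_i|$ cosets of $V_i$. In each of them, apply Lemma \ref{lem:spread} to the corresponding part of $Y$, with $\tau=\eta\beta$, $\lambda=65/64$ and $r=r_0$. Discard the products of $X_i$ with the remainders. By \eqref{eq:maximal} with $V'=V_i$, their total contribution is at most
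\[
2a(\alpha\beta)^{1/4}(\alpha_i\eta\beta)^{3/4}|V_i||V|=2a\,\eta^{3/4}(\alpha/\alpha_i)^{1/4}|X_i||Y|\leq2\eta^{1/2}a|X_i||Y|.
\]
Summing over $i$ gives at most $2\eta^{1/2}a|X||Y|$.

\smallskip
\emph{Third stage.} Fix a remaining product $X_i\times Y'$. The set $Y'$ is $(65/64,r_0)$-spread in a coset of some $V'\leqslant V_i$, on which it has density $\beta'\geq\eta\beta$, and $V'$ has codimension at most $s$ in $V_i$. Split the coset of $V_i$ containing $X_i$ into cosets of $V'$. Call one of these \emph{poor} if $X_i$ has density less than $(1-\eta)\alpha_i$ on it. The densities of $X_i$ on these cosets have mean $\alpha_i$, and are at most $(1+\eta^2)\alpha_i$ by spreadness. If $\theta$ is the proportion of poor cosets, then $1\leq\theta(1-\eta)+(1-\theta)(1+\eta^2)$, and so $\theta\leq\eta$.

Discard the products with $Y'$ of the parts of $X_i$ in poor cosets. By \eqref{eq:maximal}, their total contribution is at most
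\[
2a(\alpha\beta)^{1/4}(\alpha_i\beta')^{3/4}\,\eta|V_i||V'|=2a\,\eta\Big(\frac{\alpha\beta}{\alpha_i\beta'}\Big)^{1/4}|X_i||Y'|\leq2\eta^{1/2}a|X_i||Y'|.
\]
The products $X_i\times Y'$ are disjoint, so summing over them again gives at most $2\eta^{1/2}a|X||Y|$.

\smallskip
\emph{Conclusion.} Since $6\eta^{1/2}<1/2$, the surviving parts contribute at least $a|X||Y|/2$. One of them is therefore a rectangle $R'=(X',Y',V')$ with $a(R')\geq a/2\geq e^{-L}/2$. Here $X'$ is the part of some $X_i$ in a coset of $V'$ that is not poor. A flat of codimension at most $r_0$ in that coset has codimension at most $r_1$ in the coset of $V_i$ containing $X_i$. As $(1+\eta^2)/(1-\eta)<65/64$, the set $X'$ is $(65/64,r_0)$-spread in its coset of $V'$. The same is true of $Y'$, and both sets have density at least $e^{-7L}$ on their cosets.

Let $W$ be the coset of $V'$ containing $X'+Y'$. Let $\mu$ be the density, with respect to the uniform measure on $W$, of $x+y$ for uniformly random $(x,y)\in X'\times Y'$. Theorem \ref{thm:km}, applied in $V'$, gives $\E_W|\mu-1|^\ell\leq4^{-\ell}$. Define $\mu'=\mu$ where $|\mu-1|\leq1/2$, and $\mu'=1$ elsewhere. Then
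\[
\E_W|\mu-\mu'|\leq2^{\ell-1}\,\E_W|\mu-1|^\ell\leq2^{-\ell}\leq e^{-L}/4.
\]
Since $1/2\leq\mu'\leq3/2$ and $f,g\geq0$, we have $\mu'\phi\leq(f-g)/2$ pointwise. Hence
\[
\tfrac12\,\E_W(f-g)\geq\E_W\mu\phi-e^{-L}/4=a(R')-e^{-L}/4\geq e^{-L}/4.
\]
Finally, $W$ has codimension at most $(2L+1)\rho\leq L^{O(1)}$ in $G$, and so $\E\,1_W\cdot(f-g)\geq\exp(-L^{O(1)})$.
\end{proof}

\end{document}
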